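\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\Cs}{$C^*$-algebra}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\her}{\mathrm{her}}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\dmin}{d_{\min}}
\newcommand{\dmax}{d_{\max}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Local weak comparison and strict comparison]{Local weak comparison, strict comparison, and property (SI) for simple $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the local weak comparison property of Kirchberg and R{\o}rdam is equivalent to strict comparison for every unital simple stably finite \Cs. We do not assume nuclearity, exactness, separability or divisibility; the trace simplex is arbitrary, and quasi-traces need not be linear. In fact, strict comparison holds as soon as the positive elements in a single non-zero hereditary subalgebra, whose ranks exceed any given positive constant, have a common non-zero lower bound. We deduce that local weak comparison, weak comparison, $\alpha$-comparison, $m$-comparison and strict comparison all coincide, which solves a problem of Kirchberg and R{\o}rdam. We also express the radius of comparison exactly in terms of common lower bounds.

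Their second question, whether $\cZ$-stability implies property (SI), has a negative answer, even for exact \Cs s. The reason is that property (SI) forces nuclearity when the identity map factors approximately through matrices in the uniform $2$-norm.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\noindent A simple \Cs{} has strict comparison if the order of its positive elements can be read off from their ranks. This is the most elementary of the three regularity properties in the Toms--Winter conjecture, the other two being finite nuclear dimension and absorption of the Jiang--Su algebra $\cZ$. It is also the one among them that natural non-nuclear \Cs s most often enjoy. The conjecture has recently been proved by Evington, Hua, Schafhauser, Seth, Tikuisis and White, \cite{EHSSTW}, in combination with work of Thiel, \cite{Thiel}. The implication from strict comparison to $\cZ$-stability is also obtained in a preprint of OpenAI, \cite{OpenAI.Z}.

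The route from comparison to $\cZ$-stability goes back to Matui and Sato, \cite{MS}, and passes through their property (SI). Kirchberg and R{\o}rdam noticed in \cite{KR} that this route uses only a small part of strict comparison. It is enough that an element whose rank is \emph{everywhere} very small is dominated by an element whose rank is \emph{everywhere} large, and this is needed only in the algebra itself, not in its matrix algebras. They called this condition \emph{local weak comparison}. They showed that it is equivalent to $\cZ$-stability, and hence to strict comparison, for nuclear algebras whose extreme tracial boundary is closed and finite dimensional.

Their paper leaves two problems about non-nuclear algebras. The first, stated in \cite[Section 2]{KR} and again after \cite[Corollary 7.9]{KR}, asks whether local weak comparison, strict comparison, and several intermediate conditions agree for all simple \Cs s. The second, stated after \cite[Theorem 7.8]{KR}, asks whether $\cZ$-stability implies property (SI), at least for exact algebras. We answer the first question in the affirmative (Theorem \ref{thm:main}) and the second in the negative (Corollary \ref{cor:noSI}). Together with \cite{EHSSTW}, the first answer removes all restrictions on the trace simplex from \cite[Corollary 7.9]{KR}.

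Earlier results that upgrade weak forms of comparison to strict comparison have a divisibility hypothesis. Winter, \cite{Winter}, treated $(m,\bar m)$-pure algebras of locally finite nuclear dimension. Antoine, Perera, Robert and Thiel, \cite[Theorem 10.5]{APRT.ultra}, treated all simple $(m,\bar m)$-pure algebras, and Antoine, Perera, Thiel and Vilalta, \cite{APTV}, weakened the hypotheses further and removed simplicity. Thiel's theorem on density of ranks, \cite{Thiel}, now supplies divisibility at the level of traces. When all quasi-traces are traces, the cases of $m$-comparison and $\alpha$-comparison in our theorem therefore appear to be accessible from \cite{Thiel} and \cite{APTV}. Local weak comparison is of a different nature. The hypotheses in those papers compare ranks one quasi-trace at a time and in all matrix algebras, whereas local weak comparison says nothing about elements whose ranks overlap in range, and nothing about matrices. We use none of these results in the proof of the main theorem.

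Let us indicate how the proof goes. To embed $a$ into $b$, we write $a$ as a sum of many small pieces and embed the partial sums one after the other. The pieces may overlap heavily, but a partial sum never has larger rank than $a$. Hence a fixed amount of $b$ is still unused at every step, and all that is needed is that this unused part dominates one fixed non-zero element. So a splitting theorem, in the spirit of Serre's theorem for vector bundles, already implies comparison, and with the same constant (Theorem \ref{thm:rc}).

The main work is to obtain such a splitting theorem in all matrix algebras from a hypothesis on one small hereditary subalgebra. At a single quasi-trace, this can be done with Edwards' condition, which was established for all \Cs s in \cite{APRT.Edwards}. The local solutions must then be glued over the compact space of quasi-traces, where there are no partitions of unity and no bound on the dimension. We glue by adding maps that have a common small domain and almost orthogonal ranges. The rank of the sum is bounded by the rank of the domain, however many terms there are, so there is always room for one more term.

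The next section contains the definitions and an outline of the paper.

\section{Preliminaries and overview}

\noindent Throughout, $A$ is a unital \Cs, and $M_\infty(A)$ is the union of the matrix algebras over $A$. The hereditary subalgebra generated by a positive element $b$ is denoted by $\her(b)$. We write $a \precsim b$ for Cuntz subequivalence, $a \sim b$ for Cuntz equivalence, and $\langle a\rangle$ for the class of $a$ in the Cuntz semigroup $\Cu(A)$. The following standard facts can be found in \cite[Section 2]{Ror.UHF} and \cite[Section 2]{KR.pi}. Here $a,b,c$ are positive, and $x$ may be a rectangular matrix.
\begin{itemize}
\item[(C1)] If $h$ is self-adjoint and $h \le b$, then $h_+ \precsim b$. (Indeed, $h_+^3 \le h_+bh_+$.)
\item[(C2)] We have $a+b \precsim a \oplus b$, with equivalence if $ab=0$. If $a \in \her(b)$, then $a \precsim b$. Moreover, $(x^*x-\delta)_+ \sim (xx^*-\delta)_+$ for all $\delta \ge 0$.
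\item[(C3)] We have $a \precsim b$ if and only if $(a-\delta)_+ \precsim b$ for all $\delta>0$. In that case there is, for each $\delta>0$, an element $x$ with $x^*x=(a-\delta)_+$ and $xx^* \in \her(b)$.
\item[(C4)] If $a$ belongs to the closed ideal generated by $c$ and $\ep>0$, then $(a-\ep)_+$ is a finite sum of elements of the form $x^*cx$.
\end{itemize}

Let $QT(A)$ be the compact space of normalized $2$-quasi-traces on $A$, and let $T(A)$ be the subset of tracial states. If $A$ is simple, then $QT(A) \neq \emptyset$ precisely when $A$ is stably finite; see \cite{BH}. Each $\tau \in QT(A)$ extends to $M_\infty(A)$, and $\tau \mapsto \tau(a)$ is continuous for every $a \in M_\infty(A)_+$. The \emph{rank} $d_\tau(a) = \lim_n \tau(a^{1/n})$ is monotone for $\precsim$ and additive on direct sums. It is lower semicontinuous as a function of $\tau$, and $d_\tau((a-\delta)_+)$ increases to $d_\tau(a)$ as $\delta \to 0$. Put
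$$\dmin(a) = \inf_{\tau \in QT(A)} d_\tau(a), \qquad \dmax(a) = \sup_{\tau \in QT(A)} d_\tau(a).$$
Compactness of $QT(A)$ gives the first of the two facts below.
\begin{itemize}
\item[(R1)] The infimum defining $\dmin(a)$ is attained. If $\dmin(a)>r$, then also $\dmin((a-\delta)_+)>r$ for all sufficiently small $\delta>0$.
\item[(R2)] Let $A$ be simple, non-elementary and stably finite. Then $\dmin(a)>0$ for $a \ne 0$. Given non-zero $a,b \in A_+$ and $\ep>0$, there is $c \in \her(a)_+$ with $\|c\|=1$, $c \precsim b$ and $\dmax(c)<\ep$.
\end{itemize}
For (R2), note that a non-zero $a$ is full, and that $axb \neq 0$ for some $x$. By Glimm's lemma, cf.\ \cite[Proposition 3.10]{RR}, the algebra $\her(axb^2x^*a)$ contains arbitrarily many pairwise orthogonal and equivalent non-zero positive elements.

A \emph{functional} on $\Cu(A)$ is a map into $[0,\infty]$ that preserves zero, sums, order, and suprema of increasing sequences. The functionals that are finite on $\langle 1 \rangle$ are the non-negative multiples of the maps $d_\tau$; see \cite[Proposition 4.2]{ERS}. If $A$ is simple, then the only other functional is infinite on all non-zero classes.

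Here are the comparison properties that occur in the problem of Kirchberg and R{\o}rdam; see \cite[Definitions 2.1 and 2.2]{KR} and \cite{Winter}.

\begin{definition}\label{def:comparison}
Let $A$ be unital, simple and stably finite.
\begin{itemize}
\item[(i)] $A$ has \emph{$m$-comparison} if $a \precsim b_0 \oplus \cdots \oplus b_m$ whenever $a,b_0,\dots,b_m \in M_\infty(A)_+$ satisfy $d_\tau(a)<d_\tau(b_i)$ for all $i$ and all $\tau \in QT(A)$. The case $m=0$ is \emph{strict comparison}.
\item[(ii)] $A$ has \emph{$\alpha$-comparison}, where $1 \le \alpha<\infty$, if $kx \le \ell y$ and $k>\alpha\ell$ imply $x \le y$, for $x,y \in \Cu(A)$ and $k,\ell \in \N$.
\item[(iii)] $A$ has \emph{local weak comparison} if there is $\gamma \in [1,\infty)$ such that $a \precsim b$ for all $a,b \in A_+$ with $\gamma\cdot\dmax(a)<\dmin(b)$.
\item[(iv)] $A$ has \emph{weak comparison} if all $M_n(A)$ have local weak comparison with a common constant $\gamma$.
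\end{itemize}
\end{definition}

\noindent We shall see that each of these properties implies the following one.

\begin{definition}\label{def:LB}
A unital, simple, stably finite \Cs{} $A$ has \emph{property (LB)} if there are an integer $m \ge 1$ and a non-zero $g \in A_+$ such that the following holds. For every $\ep>0$ there is a non-zero $c \in A_+$ with
\begin{equation}\label{eq:LB}
c \precsim b_1 \oplus \cdots \oplus b_m
\end{equation}
for all $b_1,\dots,b_m \in \her(g)_+$ satisfying $\dmin(b_i)>\ep$.
\end{definition}

\noindent Nothing is required about the size of $c$, or about how it depends on $\ep$. Observe that \eqref{eq:LB} then holds, with the same $c$, for all $b_i \precsim g$ with $\dmin(b_i)>\ep$. Indeed, by (R1) and (C3), a suitable cut-down of $b_i$ is equivalent to an element of $\her(g)$ whose ranks still exceed $\ep$.

In Section \ref{sec:rc} we show that common lower bounds \emph{in all matrix algebras} determine the radius of comparison. In Section \ref{sec:global} we prove that property (LB) produces such lower bounds. Section \ref{sec:SI}, which is independent of these two sections, concerns property (SI). The main theorem and its consequences are in Section \ref{sec:main}.

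\section{Common lower bounds and the radius of comparison}\label{sec:rc}

\noindent The first lemma is the approximate complement lemma of R{\o}rdam and Winter, \cite[Lemma 7.1]{RW}. We include the short proof.

\begin{lemma}\label{lem:complement}
Let $z,b \in M_\infty(A)_+$ with $z \precsim b$, and let $\delta>0$. Then there is $b' \in \her(b)_+$ such that
$$(z-\delta)_+ \oplus b' \; \precsim \; b \; \precsim \; z \oplus b'.$$
\end{lemma}

\begin{proof}
By (C3) there is $x$ with $x^*x=(z-\delta/2)_+$ and $z_0:=xx^* \in \her(b)$. Put $h=(1-2z_0/\delta)_+$ and $b'=hbh$. As $1-h \in \her(z_0) \subseteq \her(b)$, we have $b' \in \her(b)$. The element $b'$ is orthogonal to $(z_0-\delta/2)_+$, which is equivalent to $(z-\delta)_+$. This gives the first inequality. The second follows from
$$b \le 2\,b^{1/2}h^2b^{1/2} + 2\,b^{1/2}(1-h)^2b^{1/2},$$
since the first summand is equivalent to $b'$ and the second is dominated by $z_0 \precsim z$.
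\end{proof}

\noindent The next proposition involves neither quasi-traces nor simplicity. It can be viewed as a repeated use of the lemma above and of Robert's almost Riesz decomposition property, \cite{Robert.cone}.

\begin{prop}\label{prop:greedy}
Let $a,b,c \in M_\infty(A)_+$, and suppose that $a$ belongs to the closed ideal generated by $c$. If $c \precsim b'$ for every $b' \in \her(b)_+$ with $b \precsim a \oplus b'$, then $a \precsim b$.
\end{prop}

\begin{proof}
Let $\ep>0$. By (C4) we can write $(a-\ep)_+=\sum_{j=1}^n x_j^*cx_j$. Put
$$a_k=\sum_{j=1}^k x_j^*cx_j, \qquad 0 \le k \le n.$$
Then $0 \le a_k \le a$, so $a_k \precsim a$ for all $k$. We prove by induction that $a_k \precsim b$. This is trivial for $k=0$.

Assume that $a_k \precsim b$ for some $k<n$, and let $\delta>0$. Lemma \ref{lem:complement} gives $b' \in \her(b)_+$ with
$$(a_k-\delta)_+ \oplus b' \precsim b \precsim a_k \oplus b' \precsim a \oplus b'.$$
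Hence $c \precsim b'$, by assumption. Since $a_{k+1}-\delta \le (a_k-\delta)_+ + x_{k+1}^*cx_{k+1}$, it follows from (C1) and (C2) that
$$(a_{k+1}-\delta)_+ \precsim (a_k-\delta)_+ \oplus c \precsim (a_k-\delta)_+ \oplus b' \precsim b.$$
As $\delta$ was arbitrary, $a_{k+1} \precsim b$. We conclude that $(a-\ep)_+=a_n \precsim b$ for every $\ep>0$.
\end{proof}

\begin{cor}\label{cor:splitting}
Let $A$ be a unital \Cs{} with $QT(A) \ne \emptyset$, let $r>0$, and let $c \in A_+$ be full. Suppose that $c \precsim y$ for all $y \in M_\infty(A)_+$ with $\dmin(y)>r$. Then $a \precsim b$ whenever $a,b \in M_\infty(A)_+$ satisfy
\begin{equation}\label{eq:gap}
d_\tau(a)+r<d_\tau(b), \qquad \tau \in QT(A).
\end{equation}
\end{cor}

\begin{proof}
If $b \precsim a \oplus b'$, then $d_\tau(b') \ge d_\tau(b)-d_\tau(a)>r$ for all $\tau$. Thus $\dmin(b')>r$ by (R1), and so $c \precsim b'$. Now apply Proposition \ref{prop:greedy}.
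\end{proof}

\noindent The \emph{radius of comparison} $\rc(A)$ of Toms, \cite{Toms.flat}, is the infimum of all $r>0$ for which \eqref{eq:gap} implies $a \precsim b$. (The infimum of the empty set is $\infty$.)

\begin{thm}\label{thm:rc}
Let $A$ be a unital, simple, non-elementary, stably finite \Cs. Then $\rc(A)$ is the infimum of all $r>0$ for which the set
$$\big\{ \langle y \rangle : y \in M_\infty(A)_+, \; \dmin(y)>r \big\}$$
has a non-zero lower bound in $\Cu(A)$. This infimum is zero if and only if $A$ has strict comparison.
\end{thm}

\begin{proof}
By simplicity, any non-zero class dominates the class of a non-zero, and hence full, element of $A_+$. So $\rc(A)$ is at most the infimum, by Corollary \ref{cor:splitting}. Conversely, let $r>\rc(A)$. By (R2) there is a non-zero $c \in A_+$ with $\dmax(c)<r-\rc(A)$, and then $c \precsim y$ whenever $\dmin(y)>r$.

The last claim is well known; we recall the argument. Strict comparison clearly gives $\rc(A)=0$. Suppose that $\rc(A)=0$ and that $d_\tau(a)<d_\tau(b)$ for all $\tau$. Let $\delta>0$ and put $f(t)=\min\{1,t/\delta\}$. Then
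$$d_\tau((a-\delta)_+) \le \tau(f(a)) \le d_\tau(a).$$
The function $\tau \mapsto d_\tau(b)-\tau(f(a))$ is lower semicontinuous and strictly positive, so it is bounded away from zero. Hence $(a-\delta)_+ \precsim b$ for all $\delta>0$.
\end{proof}

\section{From one quasi-trace to all quasi-traces}\label{sec:global}

\noindent In this section we show that property (LB) yields common lower bounds in all matrix algebras. We use the main result of Antoine, Perera, Robert and Thiel in \cite{APRT.Edwards}.

\begin{thm}[Edwards' condition]\label{thm:Edwards}
Let $A$ be any \Cs, let $\lambda$ be a functional on $\Cu(A)$, and let $x,y \in \Cu(A)$. Then
$$\sup\{\lambda(z) : z \le x, \; z \le y\} = \inf\{\lambda_1(x)+\lambda_2(y) : \lambda_1+\lambda_2=\lambda\},$$
where $z$ runs over $\Cu(A)$ and $\lambda_1,\lambda_2$ run over the functionals.
\end{thm}

\noindent It provides embeddings that are almost isometric as seen from one given quasi-trace.

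\begin{lemma}\label{lem:local}
Let $p \in M_m(A)_+$ and $y \in M_n(A)_+$ satisfy $d_\tau(p) \le d_\tau(y)$ for all $\tau \in QT(A)$. For each $\sigma \in QT(A)$ and $\kappa>0$ there is a contraction $w \in M_{n,m}(A)$ such that
$$ww^* \in \her(y), \qquad d_\sigma\big(p(1-w^*w)p\big)<\kappa.$$
\end{lemma}

\begin{proof}
If $\lambda_1+\lambda_2=d_\sigma$, then $\lambda_2$ is finite on $\langle 1\rangle$, so $\lambda_2(\langle y \rangle) \ge \lambda_2(\langle p \rangle)$. Hence $\lambda_1(\langle p \rangle)+\lambda_2(\langle y \rangle) \ge d_\sigma(p)$. By Theorem \ref{thm:Edwards} there is a positive element $z$ with $z \precsim p$, $z \precsim y$ and $d_\sigma(z)>d_\sigma(p)-\kappa$. After a cut-down and an application of (C3), we may assume that $z \in \her(p)$. Choose $\delta>0$ with
$$d_\sigma((z-3\delta)_+)>d_\sigma(p)-\kappa.$$

Let $f \colon [0,\infty) \to [0,1]$ be continuous, equal to $0$ on $[0,2\delta]$ and equal to $1$ on $[3\delta,\infty)$. Take $x \in M_{n,m}(A)$ with $x^*x=(z-\delta)_+$ and $xx^* \in \her(y)$. Put $w=x\,k(z)$, where $k(t)=(f(t)/(t-\delta))^{1/2}$ for $t>2\delta$ and $k(t)=0$ otherwise. Then $w^*w=f(z)$ and $ww^* \in \her(y)$.

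The element $p(1-f(z))p$ is equivalent to $(1-f(z))^{1/2}p^2(1-f(z))^{1/2}$. The latter belongs to $\her(p)$ and is orthogonal to $(z-3\delta)_+ \in \her(p)$. Its rank at $\sigma$ is therefore at most $d_\sigma(p)-d_\sigma((z-3\delta)_+)<\kappa$.
\end{proof}

\noindent Property (LB) enters through the next lemma. It finds a copy of one fixed element $c$ that lies almost under a prescribed element and is almost orthogonal to any given column of small rank.

\begin{lemma}\label{lem:room}
Let $A$ be unital, simple, non-elementary and stably finite, with property (LB) witnessed by $m$ and $g$. For every $\ep>0$ there are positive contractions $p \in M_m(A)$ and $c \in A$ with
$$\dmax(p) \le \ep, \qquad \|c\|=1, \qquad c \precsim g, \qquad \dmax(c) \le \ep/m,$$
and with the following property. For every $x \in M_{m,1}(A)$ with $x^*x \precsim c$, and every $\eta>0$, there is $t \in M_{m,1}(A)$ such that
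$$t^*t=c, \qquad \|t^*x\| \le \eta, \qquad \|t-pt\| \le \eta.$$
\end{lemma}

\begin{proof}
By (R2) there is $e_0 \in \her(g)_+$ with $\|e_0\|=1$ and $\dmax(e_0)<\ep/m$. Put
$$e=\min\{1,2e_0\}, \qquad p=e \otimes 1_m, \qquad \beta=\dmin((e_0-1/2)_+).$$
Then $\dmax(p) \le \ep$ and $0<\beta<\ep/m$. Since $1-e$ is orthogonal to $(e_0-1/2)_+$, we have $\dmax(1-e) \le 1-\beta$.

Let $c_0$ be the element provided by property (LB) for the constant $\beta/2$. Use (R2) to find $c_1 \in \her(g)_+$ with $\|c_1\|=1$, $c_1 \precsim c_0$ and $\dmax(c_1)<\beta/2$. Put $c=2(c_1-1/2)_+$. The displayed conditions on $c$ are then satisfied.

Let $x=(x_1,\dots,x_m)^T$ and $\eta$ be given. Choose $0<\theta<1$ with $m\theta \le \eta^2$, and put
$$z_i=x_ix_i^*+(1-e)^2, \qquad h_i=(\theta-z_i)_+, \qquad 1 \le i \le m.$$
By (C1), $h_i \precsim (\theta-(1-e)^2)_+$, and this element lies in $\her(e)$ because $\theta<1$. Thus $h_i \precsim g$. Next, $h_i+z_i$ is invertible, and $x_ix_i^* \sim x_i^*x_i \le x^*x \precsim c$. Hence, for all $\tau \in QT(A)$,
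$$d_\tau(h_i) \ge 1-d_\tau(z_i) \ge 1-\dmax(c)-(1-\beta)>\beta/2.$$
It follows from the observation after Definition \ref{def:LB} that $c_1 \precsim h_1 \oplus \cdots \oplus h_m$.

Put $Z=z_1 \oplus \cdots \oplus z_m$, so that $h_1 \oplus \cdots \oplus h_m=(\theta-Z)_+$. By (C3) there is $t \in M_{m,1}(A)$ with $t^*t=c$ and $tt^* \in \her((\theta-Z)_+)$. The second condition gives $t^*Zt \le \theta\, t^*t \le \theta$. Finally,
$$(1-p)^2 \le Z, \qquad xx^* \le m\,(x_1x_1^* \oplus \cdots \oplus x_mx_m^*) \le mZ,$$
whence $\|t-pt\|^2 \le \theta$ and $\|t^*x\|^2 \le m\theta$.
\end{proof}

\noindent We can now glue the local embeddings. The point of the proposition below is that $\kappa$ depends neither on $y$ nor on its matrix size.

\begin{prop}\label{prop:glue}
Let $A$, $m$ and $g$ be as in Lemma \ref{lem:room}. For every $\ep>0$ there is $\kappa>0$ such that, for each $y \in M_\infty(A)_+$ with $\dmin(y)>\ep$, there is $z \in A_+$ with
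$$z \precsim y, \qquad z \precsim g, \qquad \dmin(z)>\kappa, \qquad \dmax(z) \le \ep/m.$$
\end{prop}

\begin{proof}
Take $p$ and $c$ from Lemma \ref{lem:room}, and put
$$\kappa=\tfrac12\,\dmin((c-1/2)_+)>0.$$
Let $y \in M_n(A)_+$ with $\dmin(y)>\ep$ be given. Then $d_\tau(p) \le d_\tau(y)$ for all $\tau$.

\smallskip
\emph{A finite cover.} For $\sigma \in QT(A)$, take $w$ as in Lemma \ref{lem:local} and put $r=p(1-w^*w)p$. With $f(t)=\min\{1,8t\}$ we have
$$d_\tau((r-1/8)_+) \le \tau(f(r)) \le d_\tau(r), \qquad \tau \in QT(A).$$
The middle term is continuous in $\tau$ and is less than $\kappa$ at $\sigma$. So $d_\tau((r-1/8)_+)<\kappa$ on a neighborhood of $\sigma$. By compactness, there are contractions $w_1,\dots,w_k \in M_{n,m}(A)$ with $w_jw_j^* \in \her(y)$ such that, with $r_j=p(1-w_j^*w_j)p$,
\begin{equation}\label{eq:cover}
\min_{1 \le j \le k} d_\tau((r_j-1/8)_+)<\kappa, \qquad \tau \in QT(A).
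\end{equation}

\smallskip
\emph{The construction of $z$.} Choose $\eta>0$ with $2(k+1)\eta \le 3/8$. We construct $t_1,\dots,t_k \in M_{m,1}(A)$ such that the columns
$$s_0=0, \qquad s_j=w_1t_1+\cdots+w_jt_j \in M_{n,1}(A),$$
satisfy
\begin{equation}\label{eq:tj}
t_j^*t_j=c, \qquad \|t_j^*w_j^*s_{j-1}\| \le \eta, \qquad \|t_j-pt_j\| \le \eta.
\end{equation}
Suppose that $t_1,\dots,t_{j-1}$ have been found. As $t_i^*t_i=c$, each $t_i$ lies in the closure of $M_{m,1}(A)c$. Hence $s_{j-1}^*s_{j-1} \in \her(c)$, regardless of the size of $j$. The column $x=w_j^*s_{j-1}$ therefore satisfies $x^*x \le s_{j-1}^*s_{j-1} \precsim c$, and Lemma \ref{lem:room} provides $t_j$.

Put $z=s_k^*s_k$. As above, $z \in \her(c)$, so $z \precsim g$ and $\dmax(z) \le \ep/m$. Moreover $s_ks_k^* \in \her(y)$, so $z \precsim y$.

\smallskip
\emph{The rank of $z$.} The middle condition in \eqref{eq:tj} gives
$$\big\|s_j^*s_j-s_{j-1}^*s_{j-1}-t_j^*w_j^*w_jt_j\big\| \le 2\eta.$$
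Summing over $j$, we find that $z$ is within $2k\eta$ of $\sum_j t_j^*w_j^*w_jt_j$. In particular,
$$t_j^*w_j^*w_jt_j \le z+2k\eta, \qquad 1 \le j \le k.$$
Since $t_j$ and $p$ are contractions, the last condition in \eqref{eq:tj} gives
$$t_j^*(1-w_j^*w_j)t_j \le t_j^*r_jt_j+2\eta \le t_j^*(r_j-1/8)_+t_j+1/8+2\eta.$$
Adding these two inequalities, we obtain
$$c \le z+t_j^*(r_j-1/8)_+t_j+1/2.$$
By (C1) and (C2), this implies that $(c-1/2)_+ \precsim z \oplus (r_j-1/8)_+$ for every $j$. Given $\tau \in QT(A)$, choose $j$ according to \eqref{eq:cover}. Then $d_\tau(z)>2\kappa-\kappa=\kappa$. Thus $\dmin(z)>\kappa$ by (R1).
\end{proof}

\begin{cor}\label{cor:global}
Let $A$ be unital, simple, non-elementary and stably finite, with property (LB). For every $\ep>0$ there is a non-zero $c \in A_+$ such that $c \precsim y$ for all $y \in M_\infty(A)_+$ with $\dmin(y)>2\ep$.
\end{cor}

\begin{proof}
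Let $m$ and $g$ witness property (LB). Let $\kappa$ correspond to $\ep$ as in Proposition \ref{prop:glue}, and let $c$ be the element provided by property (LB) for the constant $\kappa$.

Suppose that $\dmin(y)>2\ep$, and put $y_0=y$. For $j=1,\dots,m$ we find $b_j$ and $y_j$ with
$$b_j \oplus y_j \precsim y_{j-1}, \qquad b_j \precsim g, \qquad \dmin(b_j)>\kappa, \qquad \dmin(y_j)>2\ep-j\ep/m.$$
Given $y_{j-1}$, we have $\dmin(y_{j-1})>\ep$, so Proposition \ref{prop:glue} gives an element $z \precsim y_{j-1}$ with the properties listed there. By (R1) there is $\delta>0$ such that $b_j:=(z-\delta)_+$ satisfies $\dmin(b_j)>\kappa$. Lemma \ref{lem:complement} gives $y_j$ with
$$b_j \oplus y_j \precsim y_{j-1} \precsim z \oplus y_j.$$
Hence $\dmin(y_j) \ge \dmin(y_{j-1})-\ep/m$, as required. It follows that $c \precsim b_1 \oplus \cdots \oplus b_m \precsim y$.
\end{proof}

\section{Property (SI) and nuclearity}\label{sec:SI}

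\noindent In this section $A$ is unital, simple and separable, and $T(A) \ne \emptyset$. We use the notation of \cite{KR}. Thus $\omega$ is a free ultrafilter on $\N$, $F(A)=A_\omega \cap A'$, and
$$\|a\|_2=\sup_{\tau \in T(A)} \tau(a^*a)^{1/2}, \qquad \|(a_n)_{n \ge 1}\|_{2,\omega}=\lim_{n \to \omega}\|a_n\|_2.$$
The trace-kernel ideal $J_A$ consists of the elements of $A_\omega$ on which $\|\cdot\|_{2,\omega}$ vanishes. By \cite[Proposition 4.6]{KR} it is a \emph{$\sigma$-ideal}: for each separable subalgebra $C \subseteq A_\omega$ there is a positive contraction $e \in J_A \cap C'$ with $ex=x$ for all $x \in C \cap J_A$.

The algebra $A$ has \emph{property (SI)} if, whenever $e,f \in F(A)$ are positive contractions with $e \in J_A$ and $\sup_k\|1-f^k\|_{2,\omega}<1$, there is $s \in F(A)$ with $s^*s=e$ and $fs=s$. This is the formulation in \cite[Definition 2.6]{KR}. Matui and Sato, \cite{MS}, proved that nuclearity and strict comparison together imply property (SI). The theorem below is a partial converse.

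\begin{definition}
We say that $A$ is \emph{tracially factorable} if there are finite dimensional \Cs s $E_n$ and completely positive contractions $\theta_n \colon A \to E_n$ and $\psi_n \colon E_n \to A$ such that $\|\psi_n(\theta_n(a))-a\|_2 \to 0$ for all $a \in A$.
\end{definition}

\begin{thm}\label{thm:SI}
If $A$ is tracially factorable and has property (SI), then $A$ is nuclear.
\end{thm}

\begin{proof}
Let $\Phi \colon A \to A_\omega$ be the map induced by the sequence $(\psi_n \circ \theta_n)_{n \ge 1}$. Then $\Phi(a)-a \in J_A$ for all $a \in A$. Apply the $\sigma$-ideal property to $C^*(A,\Phi(A))$. This gives a positive contraction $e \in J_A \cap F(A)$ such that $f:=1-e$ satisfies
$$(\Phi(a)-a)f=0, \qquad a \in A.$$
As $1-f^k \in J_A$ for all $k$, property (SI) yields $s \in F(A)$ with $s^*s=e$ and $fs=s$. The element $\Phi(a)-a$ annihilates both $f^{1/2}$ and $s$, so
\begin{equation}\label{eq:twoterms}
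f^{1/2}\Phi(a)f^{1/2}+s^*\Phi(a)s=fa+ea=a, \qquad a \in A.
\end{equation}

Lift $f^{1/2}$ and $s$ to bounded sequences $(u_n)$ and $(s_n)$ in $A$, and define completely positive maps $\psi_n' \colon E_n \to A$ by
$$\psi_n'(x)=u_n^*\psi_n(x)u_n+s_n^*\psi_n(x)s_n.$$
Then $\lim_\omega\|\psi_n'\| \le \|f+e\|=1$, and $\lim_\omega\|\psi_n'(\theta_n(a))-a\|=0$ for all $a \in A$ by \eqref{eq:twoterms}. After rescaling the maps $\psi_n'$, this shows that $A$ has the completely positive approximation property.
\end{proof}

\noindent There are unital, simple, separable, tracially AF algebras that are exact but not nuclear. Such algebras were constructed by Dadarlat, \cite{Dadarlat}. Niu and Wang, \cite{NW}, gave an example that is not $\cZ$-stable. The corollary below shows that tensoring with $\cZ$ does not restore property (SI).

\begin{cor}\label{cor:noSI}
Let $D$ be a unital, simple, separable, exact, non-nuclear, tracially AF algebra. Then $D \otimes \cZ$ is unital, simple, separable, exact and $\cZ$-stable, it has a tracial state, and it does not have property (SI).
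\end{cor}

\begin{proof}
The algebra $D$ is stably finite and has a tracial state; see \cite{Lin}. The listed positive properties of $D \otimes \cZ$ are therefore clear. It is not nuclear, because there is a conditional expectation onto $D$. By Theorem \ref{thm:SI} it remains to show that it is tracially factorable.

Let $F \subset D$ be a finite set of contractions and let $\ep>0$. By (R2) and the definition of tracially AF algebras, there is a finite dimensional subalgebra $E \subseteq D$, with unit $q$, such that $\tau(1-q)<\ep^2$ for all $\tau \in T(D)$ and $\mathrm{dist}(qxq,E)<\ep$ for all $x \in F$. Let $P \colon qDq \to E$ be a conditional expectation. For $x \in F$,
$$\|P(qxq)-x\|_2 \le \|P(qxq)-qxq\|+\|qxq-x\|_2 \le 4\ep.$$
Thus $D$ is tracially factorable.

Every tracial state on $D \otimes \cZ$ restricts to one on $D$, so $\|x \otimes z\|_2 \le \|x\|_2\|z\|$. Tensoring the approximations for $D$ with completely positive norm approximations for the nuclear algebra $\cZ$ now gives the required approximations on elementary tensors. As the maps are contractive, this suffices.
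\end{proof}

\section{The proof of the main result}\label{sec:main}

\noindent We now combine the results of Sections \ref{sec:rc} and \ref{sec:global}.

\begin{thm}\label{thm:main}
The following conditions are equivalent for every unital, simple, non-elementary, stably finite \Cs{} $A$.
\begin{itemize}
\item[(i)] $A$ has strict comparison.
\item[(ii)] $A$ has $m$-comparison for some $m \ge 0$.
\item[(iii)] $A$ has $\alpha$-comparison for some $1 \le \alpha<\infty$.
\item[(iv)] $A$ has weak comparison.
\item[(v)] $A$ has local weak comparison.
\item[(vi)] For every $\ep>0$ there is $\delta>0$ such that $a \precsim b$ for all $a,b \in A_+$ with $\dmax(a)<\delta$ and $\dmin(b)>\ep$.
\item[(vii)] $A$ has property (LB).
\end{itemize}
\end{thm}

\begin{proof}
The implications (i) $\Rightarrow$ (ii) and (i) $\Rightarrow$ (iv) $\Rightarrow$ (v) $\Rightarrow$ (vi) are immediate. Strict comparison implies that $\Cu(A)$ is almost unperforated, cf.\ \cite{Ror.Z}, which is (iii) with $\alpha=1$.

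We check that each of (ii), (iii) and (vi) implies (vii), with $g=1$. Let $\ep>0$. If (vi) holds, take any non-zero $c$ with $\dmax(c)<\delta$, which exists by (R2), and use one summand in \eqref{eq:LB}. If (ii) holds, take any non-zero $c$ with $\dmax(c)<\ep$, and use $m+1$ summands.

Suppose that (iii) holds. Choose an integer $N>\alpha$ and $c_0 \in A_+$ with $\|c_0\|=1$ and $2N\dmax(c_0)<\ep$. Put $c=(c_0-1/2)_+$. If $\dmin(b)>\ep$, then $\lambda(2N\langle c_0\rangle) \le \lambda(\langle b\rangle)$ for all functionals $\lambda$. Now \cite[Proposition 2.2.6]{Robert.cone} states that if $\lambda(x) \le \lambda(y)$ for all $\lambda$, and $x'$ is compactly contained in $x$, then $kx' \le \ell y$ for integers $k,\ell \ge 1$ with $k/\ell$ larger than any given number less than $1$. So there are $k,\ell$ with $2k>\ell$ and $2Nk\langle c\rangle \le \ell\langle b\rangle$. As $2Nk>\alpha\ell$, we get $c \precsim b$.

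Finally, (vii) $\Rightarrow$ (i) follows from Corollary \ref{cor:global} and Theorem \ref{thm:rc}.
\end{proof}

\noindent The hypotheses cannot be relaxed much. Simplicity is needed, since local weak comparison is weaker than strict comparison for homogeneous algebras, as pointed out in \cite[Section 2]{KR}. The number $m$ in Definition \ref{def:LB} cannot be allowed to depend on $\ep$. Indeed, there are simple unital AH-algebras with $0<\rc(A)<\infty$, see \cite{Toms.smooth}, and in such an algebra \eqref{eq:LB} holds with $c=1$ as soon as $m\ep>\rc(A)+1$.

The freedom to choose $g$ in property (LB) shows that strict comparison, including its statement about all matrix algebras, can be tested in an arbitrarily small part of $A$.

\begin{cor}\label{cor:hereditary}
Let $A$ be as in Theorem \ref{thm:main}, and let $D$ be a non-zero hereditary subalgebra of $A$. Suppose that $a \precsim b$ whenever $a,b \in D_+$ satisfy $d_\tau(a)<d_\tau(b)$ for all $\tau \in QT(A)$. Then $A$ has strict comparison.
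\end{cor}

\begin{proof}
Take a non-zero $g \in D_+$. Given $\ep>0$, use (R2) to find a non-zero $c \in \her(g)_+$ with $\dmax(c)<\ep$. Then \eqref{eq:LB} holds with $m=1$.
\end{proof}

\noindent The last corollary is the statement that Kirchberg and R{\o}rdam proposed after \cite[Corollary 7.9]{KR}. Besides Theorem \ref{thm:main}, it rests on the structure theorem \cite[Theorem A]{EHSSTW}. That theorem says that finite nuclear dimension, $\cZ$-stability, and almost unperforation of the Cuntz semigroup are equivalent for simple, separable, nuclear, non-elementary \Cs s.

\begin{cor}\label{cor:nuclear}
The following conditions are equivalent for every unital, simple, separable, nuclear, non-elementary, stably finite \Cs{} $A$, with no assumption on $T(A)$.
\begin{itemize}
\item[(i)] $A \cong A \otimes \cZ$.
\item[(ii)] $A$ has finite nuclear dimension.
\item[(iii)] $A$ has local weak comparison.
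\item[(iv)] $A$ has property (LB).
\end{itemize}
\end{cor}

\begin{proof}
By Theorem \ref{thm:main}, each of (iii) and (iv) is equivalent to almost unperforation of $\Cu(A)$. Now use \cite[Theorem A]{EHSSTW}.
\end{proof}

\noindent Theorem \ref{thm:main} also feeds into recent results on non-nuclear algebras. Let $A$ be as in that theorem, with property (LB). If all quasi-traces on $A$ are traces, then $A$ is pure, by \cite{Thiel}. If, moreover, $A$ has a unique tracial state, then $A$ is selfless, by \cite[Theorem 1.1]{Robert.selfless}.

Our methods do not settle the traceless and non-simple counterpart of Theorem \ref{thm:main}, namely the question from \cite{KR.Oinf} whether every weakly purely infinite \Cs{} is purely infinite. For exact algebras this is proved in \cite{OpenAI.pi}. Both Corollary \ref{cor:splitting} and Lemma \ref{lem:room} use a rank estimate to guarantee that room is left over, and we know of no substitute for that estimate in the absence of quasi-traces.

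\begin{thebibliography}{99}

\bibitem{APRT.Edwards} R.~Antoine, F.~Perera, L.~Robert, and H.~Thiel, \emph{Edwards' condition for quasitraces on $C^*$-algebras}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{151} (2021), 525--547.

\bibitem{APRT.ultra} R.~Antoine, F.~Perera, L.~Robert, and H.~Thiel, \emph{Traces on ultrapowers of $C^*$-algebras}, J. Funct. Anal. \textbf{286} (2024), 110341.

\bibitem{APTV} R.~Antoine, F.~Perera, H.~Thiel, and E.~Vilalta, \emph{Pure $C^*$-algebras}, arXiv:2406.11052.

\bibitem{BH} B.~Blackadar and D.~Handelman, \emph{Dimension functions and traces on $C^*$-algebras}, J. Funct. Anal. \textbf{45} (1982), 297--340.

\bibitem{Dadarlat} M.~Dadarlat, \emph{Nonnuclear subalgebras of AF algebras}, Amer. J. Math. \textbf{122} (2000), 581--597.

\bibitem{ERS} G.~A.~Elliott, L.~Robert, and L.~Santiago, \emph{The cone of lower semicontinuous traces on a $C^*$-algebra}, Amer. J. Math. \textbf{133} (2011), 969--1005.

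\bibitem{EHSSTW} S.~Evington, S.~Hua, C.~Schafhauser, A.~Seth, A.~Tikuisis, and S.~White, \emph{Regular simple nuclear $C^*$-algebras}, arXiv:2610.09390.

\bibitem{KR.pi} E.~Kirchberg and M.~R{\o}rdam, \emph{Non-simple purely infinite $C^*$-algebras}, Amer. J. Math. \textbf{122} (2000), 637--666.

\bibitem{KR.Oinf} E.~Kirchberg and M.~R{\o}rdam, \emph{Infinite non-simple $C^*$-algebras: absorbing the Cuntz algebra $\mathcal{O}_\infty$}, Adv. Math. \textbf{167} (2002), 195--264.

\bibitem{KR} E.~Kirchberg and M.~R{\o}rdam, \emph{Central sequence $C^*$-algebras and tensorial absorption of the Jiang--Su algebra}, J. Reine Angew. Math. \textbf{695} (2014), 175--214; arXiv:1209.5311.

\bibitem{Lin} H.~Lin, \emph{Tracially AF $C^*$-algebras}, Trans. Amer. Math. Soc. \textbf{353} (2001), 693--722.

\bibitem{MS} H.~Matui and Y.~Sato, \emph{Strict comparison and $\cZ$-absorption of nuclear $C^*$-algebras}, Acta Math. \textbf{209} (2012), 179--196.

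\bibitem{NW} Z.~Niu and Q.~Wang, \emph{A tracially AF algebra which is not $\cZ$-absorbing}, with an appendix by C.~Eckhardt, arXiv:1902.03325.

\bibitem{OpenAI.Z} OpenAI, \emph{Cuntz comparison and Jiang--Su absorption}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{OpenAI.pi} OpenAI, \emph{Weak pure infiniteness and $\mathcal{O}_\infty$ absorption}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{Robert.cone} L.~Robert, \emph{The cone of functionals on the Cuntz semigroup}, Math. Scand. \textbf{113} (2013), 161--186.

\bibitem{Robert.selfless} L.~Robert, \emph{Strict comparison and selflessness}, arXiv:2609.15776.

\bibitem{RR} L.~Robert and M.~R{\o}rdam, \emph{Divisibility properties for $C^*$-algebras}, Proc. Lond. Math. Soc. (3) \textbf{106} (2013), 1330--1370.

\bibitem{Ror.UHF} M.~R{\o}rdam, \emph{On the structure of simple $C^*$-algebras tensored with a UHF-algebra, II}, J. Funct. Anal. \textbf{107} (1992), 255--269.

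\bibitem{Ror.Z} M.~R{\o}rdam, \emph{The stable and the real rank of $\cZ$-absorbing $C^*$-algebras}, Internat. J. Math. \textbf{15} (2004), 1065--1084.

\bibitem{RW} M.~R{\o}rdam and W.~Winter, \emph{The Jiang--Su algebra revisited}, J. Reine Angew. Math. \textbf{642} (2010), 129--155.

\bibitem{Thiel} H.~Thiel, \emph{Ranks of operators and pureness of $C^*$-algebras}, arXiv:2610.06761.

\bibitem{Toms.flat} A.~S.~Toms, \emph{Flat dimension growth for $C^*$-algebras}, J. Funct. Anal. \textbf{238} (2006), 678--708.

\bibitem{Toms.smooth} A.~S.~Toms, \emph{Comparison theory and smooth minimal $C^*$-dynamics}, Comm. Math. Phys. \textbf{289} (2009), 401--433.

\bibitem{Winter} W.~Winter, \emph{Nuclear dimension and $\cZ$-stability of pure $C^*$-algebras}, Invent. Math. \textbf{187} (2012), 259--342.

\end{thebibliography}

\end{document}
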